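\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\thick}{thick}

\begin{document}

\begin{center}
\textbf{\large Cohomology of the cyclotomic Hecke algebras}
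\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
ABSTRACT. Let $W$ be a complex reflection group of rank $r$. We prove that the Hochschild cohomology of its Hecke algebra, over any commutative Noetherian ring and for any invertible parameters, is a finite module over a polynomial ring in $r$ classes of degrees $2,4,\ldots,2r$. All Iwahori-Hecke algebras of finite Coxeter groups and all Ariki-Koike algebras therefore have a theory of support varieties, in every characteristic. As an application, we compute the complexity of the trivial module at a complex root of unity for the ``spetsial'' algebras of the Coxeter groups and of $G(d,1,r)$.

\section*{Introduction}

The modular representation theory of the cyclotomic Hecke algebras has been developed on the model of finite groups. Its first layer is the partition into blocks. For the Ariki-Koike algebras, the blocks over a field were classified by Lyle and Mathas \cite{LyMa}, and the blocks over the Rouquier ring were studied by Brou\'e and Kim \cite{BK} and by Chlouveraki \cite{Ch}. Blocks only depend on the center, which is the Hochschild cohomology in degree zero. For a finite group, the next layer rests on the cohomology in all degrees. Evens \cite{Ev} and Venkov \cite{Ve} proved that it is finitely generated, and Quillen \cite{Qu} showed that its Krull dimension in characteristic $p$ is the $p$-rank of the group. These theorems are the foundation of support varieties and of the theory of complexity.

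However, a Hecke algebra has no coproduct, and the classical proofs do not apply to it. In characteristic zero, Benson, Erdmann and Mikaelian \cite{BEM} computed the cohomology of the trivial module in type $A$, and in types $B$ and $D$ at roots of unity of odd order. Linckelmann \cite{Li} deduced the finite generation of Hochschild cohomology in these cases, and Nakano and Xiang \cite{NX} studied the corresponding support varieties. To our knowledge, the question has remained open for the exceptional groups, for general Ariki-Koike algebras and, apart from special cases, in positive characteristic.

The aim of this paper is to answer it in general. Our main result is Theorem \ref{main}. If $\cH$ is the Hecke algebra of a complex reflection group of rank $r$ over a commutative Noetherian ring $k$, there are classes $c_j\in\HH^{2j}(\cH)$, $1\leq j\leq r$, such that $\HH^*(\cH,N)$ is a finite $k[c_1,\ldots,c_r]$-module for every finitely generated bimodule $N$. The theorem applies to the generic algebra, to each Rouquier block, and to each block over a field. In particular, every module over a field has complexity at most $r$, and a module without self-extensions in large degrees is projective. Moreover, the classes $c_j$ detect induction from parabolic subalgebras (Proposition \ref{strata}).

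The $c_j$ replace the Chern classes of Venkov's proof. They are the cycle classes of the intersections of $j$ independent reflecting hyperplanes. In order to define them, we construct an exact sequence of bimodules of length $2r$ whose inner terms are induced from proper parabolic subalgebras (Theorem \ref{exact}). It is a counterpart for complex reflection groups of the $q$-analogues of the Coxeter complex \cite{De,LiSc}. We view Hecke algebras as deformed orbifold fundamental groups, as in \cite{Et}. The triangularity of Section 2 is modelled on the Stokes filtration of an irregular connection, and it is combined with piecewise linear Morse theory (cf.\ \cite{BB}). The argument is uniform, once the freeness and trace theorems recalled in \S 2.1 are granted.

Finally, we relate complexity to Schur elements (Theorem \ref{schur}), using an argument on exponents due to Browder \cite{Br} and Carlson \cite{Ca}. We obtain an analogue of Quillen's theorem for all finite Coxeter groups and for $G(d,1,r)$: at a complex root of unity of order $e>1$, the complexity of the trivial module of the ``spetsial'' algebra is the number of degrees of $W$ divisible by $e$.

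\section{Cohomology and symmetric algebras}

Throughout, $k$ is a commutative Noetherian ring. In this section, all $k$-algebras are free of finite rank over $k$.

\subsection{Generalities}

Let $A$ be a $k$-algebra and $A^e:=A\otimes_kA^{\mathrm{op}}$. We set $\HH^*(A,N):=\Ext^*_{A^e}(A,N)$ and $\HH^*(A):=\HH^*(A,A)$. Tensor products of complexes are derived. We write $\thick(X)$ for the thick subcategory generated by an object $X$ of a derived category.

A class $c\in\HH^n(A)$ is a morphism $A\to A[n]$ in $D(A^e)$. Let $K(c)$ be its cone. For every complex $X$ of $A$-modules or bimodules, $c$ induces a natural morphism $X\to X[n]$, with cone $K(c)\otimes_AX$. We only use classes of even degree, which commute with each other. The following facts are standard.
\begin{itemize}
\item If $c$ acts nilpotently on $X$, then it acts nilpotently on every object of $\thick(X)$, and $X$ belongs to $\thick(K(c)\otimes_AX)$.
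\item The class $c$ acts nilpotently on $K(c)\otimes_AX$.
\end{itemize}

\begin{lemma}\label{criterion}
Let $c_1,\ldots,c_r$ be classes of positive even degrees such that $K(c_1)\otimes_A\cdots\otimes_AK(c_r)$ is a perfect complex of bimodules. Then $\HH^*(A,N)$ is a finite $k[c_1,\ldots,c_r]$-module for every finitely generated bimodule $N$.
\end{lemma}

\begin{proof}
Set $X_{r+1}:=A$, $X_j:=K(c_j)\otimes_AX_{j+1}$ and $T_j:=\Ext^*_{A^e}(X_j,N)$. Each $T_j$ is a graded $k[c_1,\ldots,c_r]$-module which is bounded below, and $T_1$ is finite over $k$. The long exact sequence of the cone embeds a shift of $T_{j+1}/c_jT_{j+1}$ in $T_j$. If $T_j$ is finitely generated, then so is $T_{j+1}$, by the graded Nakayama lemma.
\end{proof}

\subsection{Relative traces}

Let $B\subseteq A$ be symmetric algebras, with symmetrizing forms $\tau_B$ and $\tau_A$, such that $A$ is a free left $B$-module. The two forms need not be related. The ring $\End_B(A)$ is an $A$-bimodule via $(afa')(m):=f(ma)a'$. Let $\tr_B:\End_B(A)\to B/[B,B]$ be the sum of the diagonal entries in a basis. We define $\Tr_B^A:\End_B(A)\to A$ and $z_B^A\in A$ by
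$$\tau_A(\Tr_B^A(f)a)=\tau_B(\tr_B(fa))\quad(a\in A),\qquad z_B^A:=\Tr_B^A(\mathrm{id}).$$
The map $\Tr_B^A$ is a morphism of bimodules, so $z_B^A$ is central. The map $\Tr_A^A$ is the usual identification of $\End_A(A)$ with $A$.

If $\theta:A\to k$ is an algebra morphism, let $e_A\in A$ be defined by $\tau_A(e_Aa)=\theta(a)$. The \emph{Schur element} of $\theta$ is $s_A:=\theta(e_A)$. The multiples of $e_A$ are the elements of $A$ on which left multiplication is given by $\theta$.

\begin{lemma}\label{traces}
Let $B'\subseteq B\subseteq A$ be two inclusions as above.
\begin{enumerate}
\item The map $\Tr_k^A$ induces an isomorphism from the quotient of $\End_k(A)$ by the commutators with left multiplications onto $A$.
\item There is an isomorphism of bimodules
$$\Theta:A\otimes_B\End_{B'}(B)\otimes_BA\to\End_{B'}(A),$$
given by a formula independent of $B'$, such that $\Tr_{B'}^A\Theta(a\otimes f\otimes a')=a\Tr_{B'}^B(f)a'$. In particular, $\End_B(A)\simeq A\otimes_BA$. Moreover, $A$ is a free right $B$-module.
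\item For $f\in\End_B(A)$, we have $\Tr_{B'}^A(f)=\Tr_B^A(m\mapsto z_{B'}^Bf(m))$.
\item If $k$ is a domain and the restriction of $\theta$ to $B$ has Schur element $s_B\neq0$, then $\theta(z_B^A)=s_A/s_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\End_k(A)=A^*\otimes_kA$. The quotient is $A^*\otimes_AA=A^*$, which $\tau_A$ identifies with $A$.

(2) Define a morphism of $B$-bimodules $p:A\to B$ by $\tau_B(p(m)b)=\tau_A(mb)$. Since $\tau_B$ identifies $\Hom_B(A,B)$ with $A^*$, the map $a\mapsto p(\,\cdot\,a)$ is an isomorphism $A\to\Hom_B(A,B)$. This gives the last assertion. Set $\Theta(a\otimes f\otimes a')(m):=f(p(ma))a'$. This is bijective because $A$ is free over $B$ and $B$ is free over $B'$. For $x\in A$, the cyclicity of the trace gives
$$\tau_{B'}\tr_{B'}(\Theta(a\otimes f\otimes a')x)=\tau_B(\Tr_{B'}^B(f)\,p(a'xa))=\tau_A(a\Tr_{B'}^B(f)a'x).$$

(3) If a $B$-endomorphism $g$ of $A$ has matrix $(b_{ij})$, then $\tau_{B'}\tr_{B'}(g)=\sum_i\tau_B(z_{B'}^Bb_{ii})$. Apply this to $g=fa$.

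(4) The scalar $\theta(z_B^A)=\tau_A(z_B^Ae_A)$ is the value of $\tau_B\tr_B$ on the right multiplication by $e_A$. Over the field of fractions, the image of this map is a line on which it acts by $s_A$. This line is the projective $B$-module attached to the idempotent $e_B/s_B$, and $\tau_B(e_B/s_B)=1/s_B$.
\end{proof}

\subsection{Triangular complexes}

Let $\Pi$ be a simplicial convex polytope of dimension $d$, let $\Gamma$ be a finite group acting affinely on $\Pi$, and let $h$ be an affine function. By a face we mean a proper face, possibly empty. For two faces, we write $\rho\preceq\rho'$ if $\rho'=g\rho$ for some $g\in\Gamma$ such that every vertex $v$ of $\rho$ satisfies
$$gv=v\quad\text{or}\quad h(gv)>h(v).$$
Let $t$ be a real number which is not the value of $h$ at a vertex.

\begin{definition}
A triangular complex above $t$ is a chain complex $\bigoplus_\sigma N_\sigma$, indexed by the faces all of whose vertices satisfy $h>t$, with the following properties.
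\begin{itemize}
\item The degree of $N_\sigma$ is the number of vertices of $\sigma$.
\item The boundary of $N_\sigma$ lies in the sum of the $N_{\rho'}$ such that $\rho\preceq\rho'$ for some facet $\rho$ of $\sigma$.
\item For every facet $\rho$ of $\sigma$, the component $N_\sigma\to N_\rho$ is bijective.
\end{itemize}
\end{definition}

\begin{lemma}\label{morse}
If $h$ takes values on both sides of $t$ on $\Pi$, then a triangular complex above $t$ is acyclic. If $h>t$ on $\Pi$, then its homology is concentrated in degree $d$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. A small perturbation of $h$ preserves the hypotheses, so we may assume that $h$ separates the vertices. Filter the complex by the value of $h$ at the lowest vertex of a face, with value $+\infty$ for the empty face. This is a filtration by subcomplexes. If $u$ is the highest vertex of $\Pi$, then $N_{\{u\}}\to N_\emptyset$ is an acyclic subcomplex, which accounts for two steps of the filtration.

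Let $v\neq u$ be a vertex above $t$. Cut $\Pi$ near $v$ by a hyperplane stable under the stabilizer $\Gamma_v$. We obtain a simplicial polytope $\Pi_v$ of dimension $d-1$. The faces of $\Pi$ with lowest vertex $v$ correspond to the faces of $\Pi_v$ above $h(v)$. Suppose that $\rho\preceq g\rho$ as in the definition, that $h\geq h(v)$ on $\rho$, and that $v\in g\rho$. Then $v\in\rho$ and $g\in\Gamma_v$, and the same relation holds between the corresponding faces of $\Pi_v$. Thus the graded piece attached to $v$ is a triangular complex for $(\Pi_v,\Gamma_v)$ above $h(v)$, shifted by one degree.

If $v$ is not the lowest vertex of $\Pi$, then it has both higher and lower neighbours, and this piece is acyclic by induction. If $v$ is the lowest vertex, then the piece has homology in degree $d$ only.
\end{proof}

\section{Hecke algebras of complex reflection groups}

\subsection{Hecke algebras and local systems}

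Let $V$ be a Hermitian space and $W$ a finite group generated by unitary reflections of $V$. The \emph{rank} of $W$ is the codimension $r$ of $V^W$. Let $V^\circ$ be the complement of the reflecting hyperplanes. For $U\subseteq V$, set $U^\circ:=U\cap V^\circ$. We fix $\xi\in V^\circ$ and let $B(W):=\pi_1(V^\circ/W,\xi)$.

For each orbit $\mathcal C$ of reflecting hyperplanes, let $e_{\mathcal C}$ be the order of the pointwise stabilizer of one of them, and choose $u_{\mathcal C,0},\ldots,u_{\mathcal C,e_{\mathcal C}-1}\in k^\times$. The \emph{Hecke algebra} $\cH=\cH(W)$ is the quotient of $kB(W)$ by the relations $\prod_j(\mathbf s-u_{\mathcal C,j})=0$, where $\mathbf s$ is a generator of the monodromy around a hyperplane of $\mathcal C$ \cite{BMR}. It is \emph{generic} if $k$ is the ring of Laurent polynomials over $\mathbb Z$ in the $u_{\mathcal C,j}$.

We use the following theorem. Its first part, conjectured in \cite{BMR}, is the work of many authors (see \cite[\S 2.2]{CCPP}). The existence in the second part was conjectured in \cite{BMM}, and its proof was completed in \cite{CCPP}. The uniqueness is \cite[2.1]{BMM}.

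\begin{theorem}\label{free}
Let $W$ be irreducible and let $\cH$ be generic.
\begin{enumerate}
\item The algebra $\cH$ is free of rank $|W|$.
\item It has a unique symmetrizing form $\tau$ which specializes to the canonical form of the group algebra and satisfies $\tau(\beta^{-1})^*=\tau(\beta\boldsymbol\pi)/\tau(\boldsymbol\pi)$ for all $\beta\in B(W)$. Here $\boldsymbol\pi$ is the full twist and $*$ inverts the parameters.
\end{enumerate}
\end{theorem}

By taking tensor products and specializing, we see that every Hecke algebra is free of rank $|W|$ and has a canonical symmetrizing form. By uniqueness, these forms are preserved by the linear isomorphisms of reflection groups which respect the parameters.

A \emph{parabolic subgroup} is the stabilizer $P=W_y$ of a point $y\in V$. It is a reflection group \cite{St}, and it inherits parameters from $W$. Notations relative to $P$ carry the superscript $P$.

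Let $\cL$ be the local system on $V^\circ/W$ defined by the left regular $\cH$-module. The algebra $\cH$ acts on it on the right. We also regard $\cL$ as an equivariant local system on $V^\circ$, so that its fibers at $x$ and $wx$ are identified. Let $U$ be a small ball centered at $y$ and let $P=W_y$. Then $U^\circ/P$ is an open subset of $V^\circ/W$ with fundamental group $B(P)$, and the monodromy of $\cL$ on it factors through $\cH(P)$. Hence a morphism $\cL^P\to\cL$ over $U^\circ/P$ may be defined by choosing freely the image of a generator of one fiber.

\subsection{Chambers and walls}

Set $h(y):=\mathrm{Re}\langle y,\xi\rangle$. Let $\alpha$ run over linear forms defining the reflecting hyperplanes, and let
$$G:=\{y\in V\mid\alpha(y)/\alpha(\xi)\notin\mathbb R_{\leq0}\text{ for all }\alpha\}.$$
This open subset of $V^\circ$ is star-shaped with respect to $\xi$ and stable under adding positive multiples of $\xi$. Let $b$ be the flat section of $\cL$ over $G$ such that $b(\xi)=1$.

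Let $\cA$ be the $W$-stable arrangement of the real hyperplanes
$$\mathrm{Re}\,\frac{\alpha(y)}{\alpha(w\xi)}=0,\qquad\mathrm{Im}\,\frac{\alpha(y)}{\alpha(w\xi)}=0,\qquad h(wy)=h(w'y),$$
where $w,w'\in W$ and $w\neq w'$. We have $\cA^P\subseteq\cA$ for every parabolic subgroup $P$. The open cells of $\cA$ are its \emph{chambers}, and the cells of codimension one are its \emph{panels}. Chambers lie in $G$ and panels lie in $V^\circ$. A cell is \emph{adjacent} to a point if its closure contains that point.

For a chamber $C$, let $b(C)$ be the restriction of $b$ to $C$. It extends as a flat section near every point of $V^\circ$ to which $C$ is adjacent. By equivariance, we regard each $b(wC)$ as a section over $C$.

\begin{proposition}\label{walls}\
\begin{enumerate}
\item If two chambers $C$ and $C'$ are separated by a panel $S$, then
$$b(C')\in k^\times b(C)+\sum_wk\,b(wC),$$
where $w$ runs over the elements $w\neq1$ such that $h(wx)\geq h(x)$ for $x\in S$.
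\item The sections $b(wC)$, $w\in W$, span $\cL$ over $C$.
\end{enumerate}
\end{proposition}

The proof requires a local construction. Let $y\in V$ and $P=W_y$. Let $U$ be a small ball centered at $y$, meeting only the hyperplanes of $\cA$ through $y$. Choose $\varepsilon>0$ such that $y_1:=y+\varepsilon\xi$ lies in $U$. Then $y_1\in V^\circ\cap G^P$. Choose a chamber $C_1$ adjacent to $y_1$, and let $g_y$ be the value of $b(C_1)$ at $y_1$. We define the following objects over $U^\circ/P$:
\begin{itemize}
\item $\iota_y:\cL^P\to\cL$ is the morphism sending $b^P(y_1)$ to $g_y$, and $I_y$ is its image;
\item $F_y\subseteq\cL$ is the local subsystem generated by the $b(wC)$, where $C$ is adjacent to $y$ and $h(wy)>h(y)$.
\end{itemize}
We make these choices at all points $y'\in Wy$, using the translates of $U$. The $I_{y'}$ and $F_{y'}$ then live on the same open subset of $V^\circ/W$.

\begin{lemma}\label{local}\
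\begin{enumerate}
\item Suppose that Proposition \ref{walls}(1) holds for the panels adjacent to $y_1$. Then, for every chamber $C$ adjacent to $y$,
\begin{equation}\label{lead}
b(C)\in k^\times\iota_y(b^P(C))+F_y.
\end{equation}
\item Suppose that \eqref{lead} holds at all $y'\in Wy$ with $h(y')>h(y)$, and that Proposition \ref{walls}(2) holds for their stabilizers. Then $F_y$ is the sum of the corresponding $I_{y'}$. Over a chamber $C$ adjacent to $y$, it is spanned by the $b(wC)$ with $h(wy)>h(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $w\neq1$ satisfy $h(wy_1)\geq h(y_1)$. Since $h(w\xi)<h(\xi)$, we have
$$h(wy)=h(wy_1)-\varepsilon h(w\xi)>h(y_1)-\varepsilon h(\xi)=h(y).$$
Any chamber $C_2$ adjacent to $y_1$ is joined to $C_1$ by crossing panels adjacent to $y_1$. By the hypothesis and the inequality above, $b(C_2)\in k^\times b(C_1)+F_y$ near $y_1$. Now take a general point $x\in C$ close to $y$. Then $x+\varepsilon\xi$ lies in such a chamber $C_2$. The segment $[x,x+\varepsilon\xi]$ is contained in $G\cap U$, so $b$ and $\iota_y(b^P)$ are both flat along it. Since $\iota_y(b^P)=b(C_1)$ near $y_1$, we obtain \eqref{lead}.

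(2) We use descending induction on $h(y)$ within the orbit. If $y'=wy$ and $h(y')>h(y)$, then $I_{y'}\subseteq F_y$, because $g_{y'}$ is a value of one of the generating sections of $F_y$. Conversely, these sections lie in $I_{y'}+F_{y'}$ for such points $y'$, by \eqref{lead}. Finally, $I_{y'}$ is spanned over $wC$ by the $\iota_{y'}(b^{W_{y'}}(uwC))$ with $u\in W_{y'}$. Modulo $F_{y'}$, these are unit multiples of the $b(uwC)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{walls}]
We use induction on the rank, which we may take to be positive. The statement is unchanged by passing to $V/V^W$, so we assume that $V^W=0$.

Assertion (1) implies (2). Indeed, it shows that the span of the $b(wC)$ is preserved when a panel is crossed. These spans therefore form a local subsystem of $\cL$ on $V^\circ/W$. It contains the generator $b(\xi)$, so it is all of $\cL$.

Suppose that $r=1$ and $|W|=e$. The section $b$ is flat across every panel except $S=\mathbb R_{<0}\xi$. At a point of $S$, the sections $b(C)$, the $b(wC)$ for $w\neq1$, and $b(C')$ are the images of $b(C)$ under $\mathbf s^j$ for $j=0$, for $0<j<e$, and for $j=e$ respectively, up to replacing $\mathbf s$ by $\mathbf s^{-1}$. The Hecke relation is monic of degree $e$ with invertible constant term, and $h(wx)>h(x)$ on $S$ for $w\neq 1$. This gives (1).

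Suppose that $r\geq2$ and that (1) fails for some panel. Set $\nu(x):=h(x)/|x|$. Choose $y\neq0$ maximizing $\nu$ on the union of the closures of the panels for which (1) fails. Let $S$ be such a panel adjacent to $y$, with chambers $C$ and $C'$ on its two sides. We have $y\notin\mathbb R_{>0}\xi$, because $b$ is flat near this half-line. We have $y\notin\mathbb R_{<0}\xi$, because $\nu$ attains its minimum only there and $\dim S>1$. Hence $\nu(y+\varepsilon\xi)>\nu(y)$. We also have $\nu(y'+\varepsilon\xi)>\nu(y)$ for every $y'\in Wy$ with $h(y')>h(y)$.

By the choice of $y$, Lemma \ref{local}(1) applies at $y$ and at all these $y'$. Their stabilizers have smaller rank, so Lemma \ref{local}(2) applies as well. Let $P=W_y$. By induction,
$$b^P(C')\in k^\times b^P(C)+\sum_uk\,b^P(uC),$$
where $u\in P\setminus\{1\}$ and $h(ux)\geq h(x)$ on $S$. (If $S$ is not contained in a panel of $\cA^P$, then simply $b^P(C')=b^P(C)$.) Applying $\iota_y$ and \eqref{lead}, we find
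$$b(C')\in k^\times b(C)+\sum_uk\,b(uC)+F_y.$$
Now $F_y$ is spanned by the $b(wC)$ with $h(wy)>h(y)$. For such a $w$, the inequality $h(wx)>h(x)$ holds at the points of $S$ near $y$, and so on all of $S$ by the definition of $\cA$. Thus (1) holds for $S$, a contradiction.
\end{proof}

\subsection{Parabolic subalgebras}

Formula \eqref{lead} and Lemma \ref{local}(2) are now available at every point.

\begin{proposition}\label{parabolic}
Let $y\in V$ and $P=W_y$. Over $U^\circ/P$, the morphisms $\iota_{y'}$ are injective and $\cL=\bigoplus_{y'\in Wy}I_{y'}$. In particular, $\cH(P)$ is a subalgebra of $\cH$, over which $\cH$ is a free left module.
\end{proposition}

\begin{proof}
The sum of the $I_{y'}$ contains all the $b(wC)$, so the sum of the $\iota_{y'}$ is surjective. On fibers, it is a map between free $k$-modules of rank $|W|$. It is therefore bijective.
\end{proof}

Freeness over parabolic subalgebras was conjectured in \cite{MaRo}; see \cite[\S 2.3]{CCPP} for cases treated earlier. What we shall need is the triangular form \eqref{lead}. The subalgebra $\cH(P)$ is well defined up to conjugation, and Lemma \ref{traces} applies to it with the canonical forms. For a parabolic subgroup $Q\subseteq P$, we write $z_Q^P$ for the corresponding central element of $\cH(P)$.

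\section{Cohomology of the Hecke algebras}

From now on, we assume that $V^W=0$, so that $\dim_{\mathbb C}V=r$.

\subsection{An exact sequence of bimodules}

Let $\Pi$ be a $W$-stable simplicial polytope in the real space $V$, with $0$ in its interior. Let $\Sigma$ be the fan of the cones over its faces, including the cone $0$. We call $\Pi$ \emph{admissible} if every hyperplane of $\cA$ is a union of cones of $\Sigma$, and if two distinct vertices of a face are never $W$-conjugate.

Admissible polytopes exist. Take the unit ball of the norm $\sum_\ell|\ell(y)|$, where $\ell$ runs over the real linear forms of norm one defining the hyperplanes of $\cA$. Then subdivide it barycentrically, pushing the barycenters slightly outwards in an equivariant way. We fix an admissible $\Pi$.

The stabilizer $W_\sigma$ of a cone $\sigma$ fixes it pointwise. The open star $U_\sigma$ of $\sigma$ is disjoint from its other translates, and it retracts radially onto a small ball around the barycenter $y_\sigma$ of the face. Thus the constructions of \S 2.2 extend to $U_\sigma^\circ/W_\sigma$. We write $g_\sigma$ and $I_\sigma$ for $g_{y_\sigma}$ and $I_{y_\sigma}$. We orient the cones in a $W$-invariant way, giving the complex orientation to those which are open in some subspace $V^P$.

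Let $\cE_\sigma$ be the ring of endomorphisms of the local system $\cL$ over $U_\sigma^\circ/W_\sigma$. It is an $\cH$-bimodule which depends only on the orbit of $\sigma$, and
$$\cE_\sigma\simeq\End_{\cH(W_\sigma)}(\cH)\simeq\cH\otimes_{\cH(W_\sigma)}\cH.$$
The relative trace defines a morphism of bimodules $\Tr_\sigma:\cE_\sigma\to\cH$. It does not depend on base points. It depends only on the orbit of $\sigma$, because conjugation by $W$ preserves the canonical forms of the parabolic subalgebras.

If $\rho$ is a facet of $\sigma$, then $U_\sigma\subseteq U_\rho$ and we have a restriction map $\cE_\rho\to\cE_\sigma$. Using the incidence numbers $[\sigma:\rho]$, we define a cochain complex of bimodules $E$ by
$$E^i:=\bigoplus_{\sigma\in\Sigma/W,\ \dim\sigma=i}\cE_\sigma,\qquad(\delta f)_\sigma:=\sum_\rho[\sigma:\rho]f_\rho.$$
We have $E^0=\cH$. Let $\gamma_0:E^{2r}\to\cH$ be the sum of the maps $\Tr_\sigma$.

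\begin{theorem}\label{exact}
The following sequence of bimodules is exact:
$$0\to\cH\to E^1\to\cdots\to E^{2r}\xrightarrow{\ \gamma_0\ }\cH\to0.$$
\end{theorem}

\begin{proof}
By Proposition \ref{parabolic}, an element of $\cE_\sigma$ is determined by its values on the generators $g_{\sigma'}$, $\sigma'\in W\sigma$, and these values are arbitrary. Hence $E^i$ is a direct sum of fibers of $\cL$, indexed by all the cones of dimension $i$ in $\Sigma$. We claim that $\Hom_k(E,k)$ is a triangular complex for $(\Pi,W,h)$.

Let $\rho$ be a facet of $\sigma$. The element $g_\sigma$ is a value of $b(C)$ for a chamber $C$ whose closure contains $\sigma$, and hence $\rho$. Decompose it in $\cL=\bigoplus_{\rho'\in W\rho}I_{\rho'}$ over $U_\rho$. By \eqref{lead}, its component in $I_\rho$ is a unit times the parallel transport of $g_\rho$ along a path.

Let $v$ be a vertex of $\rho$, and let $W(v)$ be the set of all $w$ such that $wv=v$ or $h(wv)>h(v)$. Over the star of the ray through $v$, set $J:=I_v+F_v$. This local system has rank $|W(v)|$. By \eqref{lead} at the points $wv$, it contains $g_\sigma$ and the $g_{w\rho}$ for $w\in W(v)$. Over $U_\rho$, the corresponding $I_{w\rho}$ form a direct summand of $\cL$ of rank $|W(v)|$, so their sum is $J$. As this holds for every $v$, we obtain
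$$g_\sigma\in\bigoplus_{\rho\preceq\rho'}I_{\rho'}.$$
Distinct facets of $\sigma$ are not conjugate. Since $(\delta f)_\sigma(g_\sigma)=\sum_\rho[\sigma:\rho]f_\rho(g_\sigma)$, the claim follows.

By Lemma \ref{morse}, the complex of free modules $\Hom_k(E,k)$ has homology in degree $2r$ only. It is therefore split over $k$, and $E$ has cohomology in degree $2r$ only.

The cones of dimension at least $2r-1$ have trivial stabilizers. Their interiors form a connected open subset of $V^\circ/W$ whose fundamental group maps onto $B(W)$. Thus $H^{2r}(E)$ is the module of coinvariants of $B(W)$ acting on $\End_k(\cH)$ by conjugation. By Lemma \ref{traces}(1), $\gamma_0$ maps it isomorphically onto $\cH$.
\end{proof}

\subsection{The classes $c_j$}

For $0\leq j\leq r$, let $\gamma_j:E^{2r-2j}\to\cH$ be the sum of the maps $\Tr_\sigma$ over the orbits of cones $\sigma$ of dimension $2r-2j$ such that $W_\sigma$ has rank $j$. These are the cones which are open in a subspace $V^P$ of complex codimension $j$.

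We have $\gamma_j\delta=0$. Indeed, let $\rho$ be a facet of such a cone $\sigma\subseteq V^P$. As $\rho$ has real codimension one in $V^P$, its stabilizer is $P$. It is a facet of exactly two of the cones under consideration, both in $V^P$. They induce opposite orientations on $\rho$, and $\Tr_\sigma$ restricts to $\Tr_\rho$ for both. So their contributions cancel.

Thus $\gamma_j$ is a morphism of complexes $E\to\cH[2j-2r]$. By Theorem \ref{exact}, $\gamma_0$ is a quasi-isomorphism.

\begin{definition}
For $1\leq j\leq r$, let $c_j\in\HH^{2j}(\cH)$ be the class of $\gamma_j\gamma_0^{-1}$. For $j>r$, set $c_j:=0$.
\end{definition}

The map $\gamma_r$ is the projection of $E$ onto $E^0$. So $c_r$ is, up to sign, the class of the extension in Theorem \ref{exact}.

\begin{proposition}\label{induction}
Let $P$ be a parabolic subgroup. For a suitable admissible polytope for $P$, the following holds for all $j\geq1$. If $N$ is a complex of $\cH(P)$-modules, or of $(\cH(P),\cH)$-bimodules, then $c_j$ acts on $\cH\otimes_{\cH(P)}N$ as $1\otimes c_j^P$.
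\end{proposition}

\begin{proof}
Let $m$ be the rank of $P$ and let $\sigma$ be a cone which is open in $V^P$. The cones containing $\sigma$ project to a fan in $V/V^P$. Subtract from the gauge function of $\Pi$ a $P$-invariant linear form which supports $\Pi$ exactly along the face of $\sigma$. On the cones containing $\sigma$, the difference induces a convex piecewise linear function on $V/V^P$. Its unit ball is an admissible polytope for $P$ with the fan above. Let $E^P$ be the corresponding complex.

The orbits of cones containing $\sigma$ define a subcomplex $E(\sigma)$ of $E$. Over $U_\sigma$, we have $\cL=\cL^P\otimes_{\cH(P)}\cH$. Lemma \ref{traces}(2) therefore gives an isomorphism
$$E(\sigma)\simeq\bigl(\cH\otimes_{\cH(P)}E^P\otimes_{\cH(P)}\cH\bigr)[2m-2r].$$
Under it, the restriction of $\gamma_j$ becomes $\mu\circ(1\otimes\gamma_j^P\otimes1)$ for $0\leq j\leq m$, where $\mu:\cH\otimes_{\cH(P)}\cH\to\cH$ is the multiplication. For $j>m$, the restriction is zero.

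Taking $j=0$, we see that the inclusion $E(\sigma)\subseteq E$ represents $\mu[-2r]$. Consequently $c_j\circ\mu=\mu\circ(1\otimes c_j^P\otimes1)$. By adjunction, $c_j$ and $c_j^P$ have the same image in $\HH^{2j}(\cH(P),\cH)$. Tensoring this common image with $N$ gives a morphism $N\to\cH\otimes_{\cH(P)}N[2j]$, which is adjoint to both of the morphisms in the statement.
\end{proof}

\subsection{Finite generation}

Let $\cT_j$ be the thick subcategory of $D(\cH^e)$ generated by the bimodules $\cH\otimes_{\cH(P)}\cH$, where $P$ has rank at most $j$. Then $\cH\in\cT_r$, and $\cT_0$ is the category of perfect complexes.

\begin{lemma}\label{step}
For $1\leq j\leq r$, the functor $K(c_j)\otimes_\cH-$ sends $\cT_j$ into $\cT_{j-1}$.
\end{lemma}

\begin{proof}
It is enough to consider $X=\cH\otimes_{\cH(P)}\cH$. If $P$ has rank less than $j$, then $K(c_j)\otimes_\cH X$ is the cone of a morphism in $\cT_{j-1}$. If $P$ has rank $j$, then Proposition \ref{induction} gives
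$$K(c_j)\otimes_\cH X\simeq\cH\otimes_{\cH(P)}K(c_j^P)\otimes_{\cH(P)}\cH.$$
Up to a shift, $K(c_j^P)$ is the part of $E^P$ in positive degrees. Its terms are sums of bimodules $\cH(P)\otimes_{\cH(Q)}\cH(P)$ with $Q$ of rank less than $j$.
\end{proof}

Applying the lemma $r$ times, we find that $K(c_1)\otimes_\cH\cdots\otimes_\cH K(c_r)$ is perfect. Lemma \ref{criterion} now gives our main result.

\begin{theorem}\label{main}
Let $\cH$ be the Hecke algebra of a complex reflection group of rank $r$, over a commutative Noetherian ring $k$ and with arbitrary invertible parameters. For every finitely generated bimodule $N$, the module $\HH^*(\cH,N)$ is finite over $k[c_1,\ldots,c_r]$. In particular:
\begin{enumerate}
\item $\HH^*(\cH)$ is a finitely generated $k$-algebra.
\item If $M$ and $M'$ are finitely generated $\cH$-modules and $M$ is projective over $k$, then
$$\Ext^*_\cH(M,M')=\HH^*(\cH,\Hom_k(M,M'))$$
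is a finite $k[c_1,\ldots,c_r]$-module.
\end{enumerate}
\end{theorem}

The same statements hold for every block of $\cH$, since its cohomology is a direct factor. The Rouquier ring is Noetherian, so they hold for the Rouquier blocks of every cyclotomic Hecke algebra. By \cite{BrKl}, they also hold for the cyclotomic quiver Hecke algebras of type $A_{e-1}^{(1)}$, or $A_\infty$, over a field containing an element of multiplicative order $e$, or of infinite order.

\subsection{Support varieties}

\begin{proposition}\label{strata}
Let $X$ be a bounded complex of finitely generated $\cH$-modules and let $0\leq j\leq r$. The following assertions are equivalent.
\begin{description}
\item[(i)] The classes $c_{j+1},\ldots,c_r$ act nilpotently on $X$.
\item[(ii)] The complex $X$ lies in the thick subcategory generated by the modules $\cH\otimes_{\cH(P)}N$, with $N$ finitely generated and $P$ of rank at most $j$.
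\end{description}
If $k$ is a field or a discrete valuation ring, then $X$ is perfect if and only if all the $c_i$ act nilpotently on it.
\end{proposition}

\begin{proof}
By Proposition \ref{induction}, $c_i$ acts by zero on modules induced from a parabolic subgroup of rank less than $i$. So (ii) implies (i). If (i) holds, then $X$ belongs to $\thick(Y\otimes_\cH X)$, where $Y:=K(c_{j+1})\otimes_\cH\cdots\otimes_\cH K(c_r)$. By Lemma \ref{step}, $Y\in\cT_j$, and (ii) follows. The last assertion is the case $j=0$.
\end{proof}

Let $k$ be a field and $M$ a finitely generated $\cH$-module. The \emph{complexity} $\cx(M)$ is the least $n\geq0$ such that the $i$-th term of a minimal projective resolution of $M$ has dimension $O(i^{n-1})$. The \emph{support variety} $\mathcal V(M)$ is the support of $\Ext^*_\cH(M,M)$ in $\mathrm{Spec}\,k[c_1,\ldots,c_r]$.

\begin{corollary}\label{variety}
We have $\cx(M)=\dim\mathcal V(M)\leq r$ for $M\neq0$. If $\Ext^i_\cH(M,M)=0$ for all large $i$, then $M$ is projective.
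\end{corollary}

\begin{proof}
The growth of the minimal resolution is that of $\Ext^*_\cH(M,\cH/\mathrm{rad}\,\cH)$. This module is finite over $k[c_1,\ldots,c_r]$. Its support is $\mathcal V(M)$, because $M\in\thick(\cH/\mathrm{rad}\,\cH)$. Under the last hypothesis, $M$ is perfect by Proposition \ref{strata}. It is then projective, because $\cH$ is symmetric.
\end{proof}

When $k$ is algebraically closed, Theorem \ref{main} provides the finiteness hypothesis of \cite{EHSST} and \cite{BeSo}. Thus an indecomposable module of complexity one is periodic, and a block having a module of complexity at least three is wild.

\begin{example}
Take $W=G(d,1,r)$ with $d\geq2$. Choose the parameters so that $\cH=(k[s]/(s-1)^d)\wr\mathfrak S_r$. This algebra is free over $(k[s]/(s-1)^d)^{\otimes r}$, whose simple module has complexity $r$. So the bound of Corollary \ref{variety} is attained.
\end{example}

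\subsection{The ``spetsial'' case}

Let $\cH$ be defined over a discrete valuation ring $\cO$ containing $\mathbb Q$, with uniformizer $\varpi$. Let $\theta:\cH\to\cO$ be an algebra morphism, $L$ the corresponding module of rank one, and $\bar L:=L/\varpi L$. For a parabolic subgroup $P$, let $s_P$ be the Schur element of the restriction of $\theta$ to $\cH(P)$. We assume that all the $s_P$ are non-zero, and denote by $a(P)$ the valuation of $s_P$. By Lemma \ref{traces}(4), $\theta(z_Q^P)=s_P/s_Q$. Hence $a(Q)\leq a(P)$ for $Q\subseteq P$.

\begin{theorem}\label{schur}
The complexity of $\bar L$ over $\cH/\varpi\cH$ is at most $a(W)$. It is equal to $a(W)$ if every parabolic subgroup $P\neq1$ contains a maximal proper parabolic subgroup $Q$ such that $a(P)\leq a(Q)+1$.
\end{theorem}

\begin{proof}
We prove the inequality by induction on the rank. Induction of modules does not increase complexity. Suppose that $a(P)=a(W)$ for a proper parabolic subgroup $P$. Multiplication by $z_P^W$ factors through $\cH\otimes_{\cH(P)}\cH$ and is invertible on $\bar L$. So $\bar L$ is a direct summand of the module induced from its restriction, and $\cx(\bar L)\leq a(P)$. Otherwise, tensor the sequence of Theorem \ref{exact} with $\bar L$. We obtain a self-extension of $\bar L$ whose inner terms have complexity at most $a(W)-1$. This gives $\cx(\bar L)\leq a(W)$.

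Now suppose that the last hypothesis holds, and set $R:=\Ext^*_\cH(L,L)$. We first show that $\varpi c_j$ vanishes in $R$ for $j\geq1$. Let $P$ have rank $j$, and let $\gamma_P$ be the part of $\gamma_j$ coming from the cones in the conjugates of $V^P$. It is a morphism of complexes, and $\gamma_j$ is a sum of such morphisms. Choose $Q\subset P$ as in the hypothesis, so that $V^P$ is a complex hyperplane of $V^Q$.

The cellular complex of the cones of $V^Q$ computes its Borel-Moore homology, so it is exact below its top degree. The sum of the cones which are open in $V^P$ is thus the boundary of an integral chain $\sum\beta_\sigma\sigma$. Here the cones $\sigma$ have real codimension one in $V^Q$, so they have stabilizer $Q$. Set $\eta(f):=\sum\beta_\sigma\Tr_\sigma(f_\sigma)$ for $f\in E^{2r-2j+1}$.

Let $\rho$ be a facet of one of these cones $\sigma$. We have $\cE_\rho\otimes_\cH L=\Hom_{\cH(W_\rho)}(\cH,L)$. By Lemma \ref{traces}(3), the restriction of $\Tr_\sigma$ to this module is $(s_{W_\rho}/s_Q)\Tr_\rho$, which does not depend on $\sigma$. Therefore, on $E\otimes_\cH L$,
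$$\eta\delta=|N_W(P):P|\,\frac{s_P}{s_Q}\,\gamma_P.$$
The scalar divides $\varpi$, so $\varpi\gamma_P$ is null-homotopic. This proves that $\varpi c_j=0$ in $R$. As $R$ is finite over $\cO[c_1,\ldots,c_r]$, it follows that $\varpi R^i=0$ for all large $i$.

The module $R/\varpi R$ embeds in the cohomology of $\bar L$, so its Krull dimension $n$ is at most $\cx(\bar L)$. Choose homogeneous elements $\zeta_1,\ldots,\zeta_n$ of $\cO[c_1,\ldots,c_r]$, of large degrees $d_1,\ldots,d_n$, which form a system of parameters for $R/\varpi R$. By Nakayama's lemma, $R/(\zeta_1,\ldots,\zeta_n)R$ vanishes in large degrees. So a power of each $c_j$ lies in $\mathrm{Ann}(R)+(\zeta_1,\ldots,\zeta_n)$. Hence all the $c_j$ act nilpotently on
$$X:=K(\zeta_1)[-1]\otimes_\cH\cdots\otimes_\cH K(\zeta_n)[-1]\otimes_\cH L,$$
and $X$ is perfect by Proposition \ref{strata}.

Each $K(\zeta_i)[-1]$ is an extension of $\cH$ by $\cH[d_i-1]$. Thus $X$ has a filtration $X=X^0\supseteq\cdots\supseteq X^{n+1}=0$ with
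$$X^m/X^{m+1}\simeq\bigoplus_{I\subseteq\{1,\ldots,n\},\ |I|=m}L\Bigl[\sum_{i\in I}(d_i-1)\Bigr].$$
For $m\geq1$, the obstruction to lifting a morphism $L\to X/X^m$ to $X/X^{m+1}$ lies in a sum of groups $R^i$ with $i$ large. It is killed by $\varpi$. Starting from the identity of $L=X/X^1$, we find that $\varpi^n\mathrm{id}_L$ factors through the perfect complex $X$. Since $\cH$ is symmetric over $\cO$, it then factors through a projective module \cite{Bu}. Every composite $L\to\cH\to L$ is a multiple of $\theta(e_\cH)=s_W$. We conclude that $a(W)\leq n\leq\cx(\bar L)$.
\end{proof}

The \emph{spetsial} algebra has the parameters $u_{\mathcal C,0}=q$ and $u_{\mathcal C,j}=\exp(2\pi ij/e_{\mathcal C})$ for $j\neq0$. Its \emph{trivial module} is given by $\mathbf s\mapsto q$. For a Coxeter group, this is the Iwahori-Hecke algebra with equal parameters.

\begin{corollary}\label{spetsial}
Let $W$ be a finite Coxeter group or $G(d,1,r)$, and let $\zeta\in\mathbb C$ be a root of unity of order $e>1$. At $q=\zeta$, the complexity of the trivial module of the spetsial algebra is the number of degrees of $W$ divisible by $e$.
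\end{corollary}

\begin{proof}
Take $\cO=\mathbb C[[q-\zeta]]$. Every parabolic subgroup $P$ is a product of groups of the two kinds considered. Up to a unit, $s_P$ is the Poincar\'e polynomial $\prod_i(q^{d_i}-1)/(q-1)$, where the $d_i$ are the degrees of $P$ (cf.\ \cite{BMM}, and the formula for the Schur elements of $G(d,1,r)$ recalled in \cite[\S 3]{Ch}). So $a(P)$ is the number of degrees of $P$ divisible by $e$. It suffices to check the hypothesis of Theorem \ref{schur} for irreducible $P$.

For $P=G(d,1,m)$, whose degrees are $d,2d,\ldots,md$, take $Q=G(d,1,m-1)$.

Let $P$ be a Coxeter group, acting on its real reflection representation. By \cite[Theorem 3.4]{Sp}, $a(P)$ is the largest dimension of a $\zeta$-eigenspace of an element of $P$. Let $w$ attain it and let $s\in P$ be a reflection. The orthogonal transformations $w$ and $ws$ have opposite determinants, so one of them fixes a non-zero vector. That element lies in a maximal proper parabolic subgroup $Q$, and its $\zeta$-eigenspace has dimension at least $a(P)-1$. Hence $a(Q)\geq a(P)-1$.
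\end{proof}

\begin{example}
For $\mathfrak S_n$, we recover the value $\lfloor n/e\rfloor$ of \cite{BEM}. For $E_8$, the complexity is $8$ if $e=2$, is $4$ if $e=3,4,6$, and is $2$ if $e=5,8,10,12$. The hypothesis of Theorem \ref{schur} cannot be dropped. The group $G_4$ has degrees $4$ and $6$, but its proper parabolic subalgebras are semisimple at $q=-1$. By Theorem \ref{exact}, all modules then have complexity at most one.
\end{example}

\end{document}
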